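\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\rn{\mathbb R^n}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\id{\operatorname{id}}
\def\loc{\operatorname{loc}}
\def\Ex{\mathbb E}
\def\eps{\varepsilon}
\def\mS{\mathcal S}

\title[Countably piecewise affine approximation]{Countably piecewise affine approximation of a Sobolev homeomorphism and its inverse in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge2$ and $p>n-1$. We show that a homeomorphism $f$ with $f,f^{-1}\in W^{1,p}$ and with the Lusin properties $(N)$ and $(N^{-1})$ is a limit of countably piecewise affine homeomorphisms, with strong convergence of the mappings and of their inverses. For $n\ne4$, the approximation of $f$ alone needs only $f\in W^{1,p}$ and $J_f\neq0$ a.e. The affine pieces cover almost all of the domain, but they need not be locally finite.
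\end{abstract}

\maketitle

\section{Introduction}

Ball \cite{B}, who attributes the problem to Evans, asked whether invertible Sobolev mappings are limits of piecewise affine invertible mappings. Iwaniec, Kovalev and Onninen \cite{IKO} added the requirement that the inverses converge too.

\begin{ques}\label{Q}
Let $f:\Omega\to\Omega'$ be a homeomorphism of class $W^{1,p}$ between open subsets of $\rn$.
\begin{enumerate}
\item[a)] Are there piecewise affine homeomorphisms, or diffeomorphisms, $f_k$ with $f_k\to f$ in $W^{1,p}$?
\item[b)] If $f^{-1}\in W^{1,p}$, can we also have $f_k^{-1}\to f^{-1}$ in $W^{1,p}$?
\end{enumerate}
\end{ques}

The question comes from Nonlinear Elasticity, where one minimizes
$$
I(f)=\int_\Omega W(Df)\,dx
$$
over injective deformations and $W(M)\to\infty$ as $\det M\to0$. An answer to a) gives no control of such an energy, since the approximations may compress a small part of the body very strongly. This is the reason for asking b).

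In the plane a) was settled in \cite{IKO} for $p>1$ and in \cite{HP} for $p=1$. For $n=3$ it is answered positively in the recent preprints \cite{O}, which leave the convergence of the inverses aside. Part b) is known in the plane for $p=1$ \cite{P} and for bi-Lipschitz mappings \cite{DP}. We refer to \cite{H} for a survey.

For $n\ge4$ and small $p$ the answer is negative. If $p<[n/2]$, the Jacobian of a $W^{1,p}$ homeomorphism can change sign \cite{HV,CHT}. Campbell, D'Onofrio and Hencl \cite{CDH} showed that for $n=4$ and $p<\frac32$ it can even have the wrong sign almost everywhere, with the Lusin $(N)$ and $(N^{-1})$ conditions in force. This obstruction disappears for $p>[n/2]$ \cite{HM}. We are not aware of a published positive result for general Sobolev homeomorphisms in a) for $n\geq4$, or in b) for $n\ge3$.

We give such results for the notion of a piecewise affine mapping that is customary in convex integration (see e.g.\ \cite{MS}). A homeomorphism $g$ on $\Omega$ is \emph{countably piecewise affine} if almost all of $\Omega$ is covered by countably many disjoint open sets on each of which $g$ is affine. In what follows $\Omega,\Omega'\subset\rn$ are bounded open sets.

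\begin{thm}\label{main}
Let $n\ge2$ and $n-1<p<\infty$. Let $f:\Omega\to\Omega'$ be a homeomorphism with $f\in W^{1,p}(\Omega,\rn)$ and $f^{-1}\in W^{1,p}(\Omega',\rn)$. If $p<n$, assume also that $f$ satisfies the $(N)$ and $(N^{-1})$ conditions. Then there are countably piecewise affine homeomorphisms $f_k$ of $\Omega$ onto $\Omega'$ such that $f_k-f\in W^{1,p}_0$ and
$$
f_k\to f,\qquad f_k^{-1}\to f^{-1}\qquad\text{uniformly and in }W^{1,p}.
$$
\end{thm}

The theorem includes dimension four and the conformal exponent $p=n$. Some lower bound on $p$ is necessary. Indeed, a sense-preserving countably piecewise affine homeomorphism has positive Jacobian a.e., so the mapping of \cite{CDH} has no such approximation. Outside dimension four we need much less from the inverse.

\begin{thm}\label{main2}
Let $n\ge2$, $n\ne4$ and $n-1<p<\infty$. Let $f:\Omega\to\Omega'$ be a homeomorphism in $W^{1,p}(\Omega,\rn)$ with $J_f\ne0$ a.e. Then there are countably piecewise affine homeomorphisms $f_k$ of $\Omega$ onto $\Omega'$ such that $f_k-f\in W^{1,p}_0$ and $f_k\to f$ uniformly and in $W^{1,p}$. If $f^{-1}\in W^{1,q}$ for some $1\le q<n$, we can also have $f_k^{-1}\to f^{-1}$ in $W^{1,q}$.
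\end{thm}

Theorem \ref{main} gives approximation in energy.

\begin{corollary}\label{cor}
Let $p\ge n$ and let $f$ in Theorem \ref{main} be sense-preserving. Then $I(f_k)\to I(f)$ for every $W$ that is continuous on $\{\det M>0\}$ and satisfies
$$
|W(M)|\le C\bigl(1+|M|^p+|M^{-1}|^p\det M\bigr).
$$
\end{corollary}

These results are not a full answer to Question \ref{Q}. The pieces may accumulate on a closed null set inside $\Omega$, so we obtain neither locally finite triangulations nor diffeomorphisms. In particular, for $n\le3$ the first conclusion of Theorem \ref{main2} is weaker than \cite{IKO,O}.

\subsection{Outline of the construction and its sources}

Near almost every point, $f$ is close to the identity after an affine normalization. It is enough to make it equal to the identity on a cube of definite size at a small cost in energy. The theorems then follow by exhaustion.

In Section \ref{imm} we conjugate $f$ by an immersion whose derivative blows up at the boundary of the cube. This produces smaller and smaller copies of $f$, which tend to the identity there. The immersion is not defined everywhere, so small holes remain. This is a form of the torus trick of Kirby \cite{K} and Sullivan \cite{Su}. Immersions of a skeleton and the Schoenflies theorem are used for a Sobolev cut-off in dimension three in \cite{O}, and Sections \ref{imm} and \ref{fill1} carry that idea over to other dimensions.

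The main new step is Section \ref{fill2}, where we fill the holes with control of the inverse. We make the boundary data $\gamma$ of a hole periodic in the radial direction, by a product of the form $\gamma\circ\gamma^{-1}\circ\gamma$ with the three factors taken at different radii. This furling device is classical in topology, see \cite{Si} and also \cite{GV}.

Sobolev mappings cannot be composed in general. They can be if a random translation is put between the factors, by an averaging argument of the kind used in \cite{HKL}. But then the factors no longer cancel where they should, and we are left with errors of the form $\gamma\circ(\text{translation})\circ\gamma^{-1}$. Switching the translation off along a hypersurface may cost infinite energy. We therefore apply the immersion a second time, now to the error. In each new hole we switch the translation off along a sphere, and we shrink that sphere to a point in the domain and in the target. The volume gained in this way outweighs the energy lost, even when $p=n$ and the modulus of continuity is only logarithmic.

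\section{Preliminaries}

We write $|x|$ for the Euclidean norm, $\|x\|$ for the maximum norm and $|M|$ for the operator norm. An embedding is a continuous injective mapping. We put
$$
Q_r=\{\|x\|<r\},\quad \Sigma=\partial Q_1,\quad A=Q_2\setminus\overline Q_{1/2},\quad A^+=Q_4\setminus\overline Q_{1/4},
$$
and $T_\tau(x)=x+\tau$. Throughout, $p>n-1$. For an embedding $g$ of an open set $U$ let
$$
E(g)=\int_U|Dg-I|^p+\int_{g(U)}|Dg^{-1}-I|^q ,
$$
where $I$ is the identity matrix. An integral is taken to be infinite if the mapping in it is not in $W^{1,1}_{\loc}$. We treat three settings together:
\begin{enumerate}
\item[(I)] $q=p$;
\item[(II)] $n\ne4$ and $1\le q<n$;
\item[(III)] $n\neq4$, and the second integral is omitted.
\end{enumerate}
All constants may depend on $n,p,q$.

\begin{definition}
For $0<\eta\le\frac1{100}$, an \emph{$\eta$-germ} is an embedding $\gamma:A^+\to\rn$ with $|\gamma-\id|\le\eta$. A \emph{germ} is a $\frac1{100}$-germ. A \emph{filling} of a mapping $\gamma$ is an embedding $G:Q_2\to\rn$ with $G=\gamma$ on $Q_2\setminus Q_{7/4}$.
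\end{definition}

Embeddings of open sets are open mappings, so a filling of a germ has values in $Q_3$.

\subsection{Sobolev homeomorphisms}
The following facts can be found in \cite{HK}. An embedding $g\in W^{1,p}$, $p>n-1$, is differentiable a.e. By the area formula it satisfies $(N^{-1})$, that is, preimages of null sets are null, if and only if $J_g\ne0$ a.e. An embedding $g\in W^{1,n}$ satisfies $(N)$, that is, images of null sets are null. It also satisfies
\begin{equation}\label{mod}
|g(x)-g(z)|^n\le\frac{C}{\log(s/|x-z|)}\int_{B(x,s)}|Dg|^n\qquad\text{for }|x-z|<\tfrac s2,
\end{equation}
whenever $B(x,s)$ lies in its domain. In particular the mapping in Theorem \ref{main} always satisfies both Lusin conditions. By the ACL characterization, points and boundaries of cubes are removable for continuous mappings with derivative in $L^p$, $p\ge 1$.

\subsection{Topological tools}

\begin{lemma}\label{deg}
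Let $U=A$ or $U=Q_2$. Let $g:U\to\rn$ be continuous and agree, outside a compact subset of $U$, with an embedding $\varphi$ of $A$. Let $Z\subset U$ be compact, with $g=\id$ on $Z$ and $g^{-1}(Z)=Z$. If $g$ is a sense-preserving local homeomorphism on $U\setminus Z$, then $g$ is an embedding.
\end{lemma}

\begin{proof}
Let $V\subset\subset U$ be a concentric shell or cube that contains $Z$ and the compact subset. By the Jordan--Brouwer theorem $|\deg(g,V,\cdot)|\le1$, and every point of $\varphi(\partial V)$ is a limit of points of degree $0$. A point outside $Z\cup\varphi(\partial V)$ has exactly as many preimages in $V$ as its degree. Since $g$ is open on $V\setminus Z$, no point of $V$ is mapped to $\varphi(\partial V)$. Thus $g$ is injective on $V$, and such sets exhaust $U$.
\end{proof}

We use three classical theorems. The first is the relative form of Hirsch's theorem; see \cite{Hi} and \cite[Section 7.2]{EM}.

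\begin{thm}\label{hirsch}
Let $\sigma\subset\rn$ be a simplex of dimension less than $n$ and let $V\subset\rn$ be open. Let $u$ and $\Phi$ be continuous mappings of a neighbourhood of $\sigma$ into $V$ and into $GL^+(n)$ respectively. Assume that near $\partial\sigma$ the mapping $u$ is smooth and $Du=\Phi$. Then there is a smooth immersion $j$ of a neighbourhood of $\sigma$ into $V$ such that $j=u$ near $\partial\sigma$, and $Dj$ is homotopic to $\Phi$ in $GL^+(n)$ relative to a neighbourhood of $\partial\sigma$.
\end{thm}

\begin{thm}[Brown \cite{Br}]\label{brown}
Let $K\subset\rn$ be the compact set bounded by a bicollared topological $(n-1)$-sphere, and let $N\supset K$ be open. Then there are $z\in N$ and a homeomorphism of $\rn\setminus\{z\}$ onto $\rn\setminus K$ that is the identity outside a compact subset of $N$.
\end{thm}

\begin{thm}[Sullivan \cite{Su}, see \cite{TV}]\label{sullivan}
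Let $n\ne4$. Let $h:U\to V$ be a homeomorphism between open subsets of $\rn$ that is locally bi-Lipschitz near a relatively closed set $X\subset U$. Then there is a locally bi-Lipschitz homeomorphism of $U$ onto $V$ that agrees with $h$ on $X$.
\end{thm}

\subsection{Composition and averaging}
Below, $\tau$ is uniformly distributed in a ball $B(0,\lambda)\subset\rn$, and $\Ex$ denotes the average over $\tau$. All our mappings depend continuously on $\tau$. Their energies are then lower semicontinuous in $\tau$, and so measurable.

\begin{lemma}\label{comp}
Let $u\in W^{1,p}(U,\rn)$ and $v\in W^{1,p}(V,\rn)$ be continuous. Let $\alpha_\tau$ be $L$-Lipschitz mappings, continuous in $\tau$, that send $u(U)$ into a fixed compact subset of $V$. Let $m$ and $w$ be positive continuous functions on $U$. Assume that for every $y\in U$ the distribution of $\alpha_\tau(u(y))$ has density at most $m(y)$. Then
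$$
\Ex\int_Uw\,|D(v\circ\alpha_\tau\circ u)|^p\le L^p\int_V|Dv|^p\int_Uw\,m\,|Du|^p.
$$
\end{lemma}

\begin{proof}
For smooth $v$ the integrand on the left is at most $L^pw\,|Dv(\alpha_\tau\circ u)|^p|Du|^p$, and we take the average over $\tau$ first. In general we mollify $v$. For every $\tau$ the compositions converge uniformly, and the claim follows from lower semicontinuity (recall that $p>1$) and Fatou's lemma.
\end{proof}

\subsection{Radial mappings}
For $\|y\|>1$ put $d=d(y)=\|y\|-1$. Let $r$ be an increasing homeomorphism of $[0,\infty)$, locally bi-Lipschitz on $(0,\infty)$, with $r(d)=1+d$ for $d\ge\frac12$. Then
\begin{equation}\label{R}
R(y)=r(d)\,\frac{y}{\|y\|}
\end{equation}
is a locally bi-Lipschitz homeomorphism of $\rn\setminus\overline Q_1$ onto $\rn\setminus\{0\}$, and $R=\id$ outside $Q_{3/2}$. Where $d<\frac12$ and $r'\ge r$ we have
\begin{equation}\label{DR}
|DR|\le Cr',\qquad |(DR)^{-1}|\le C/r,\qquad J_R\le Cr^{n-1}r'.
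\end{equation}

\begin{lemma}\label{profile}
Let $1\le q<n$ and let $\omega$ be positive and continuous on $(0,\frac18]$. We can choose $r$ so that the function $|DR|+|(DR)^{-1}|^qJ_R$ is at most $C$ everywhere, and at most $C\omega(d)$ for $d\le\frac18$. Here $C$ does not depend on $\omega$.
\end{lemma}

\begin{proof}
Let $s=\min\{1,n-q\}$. For $d\le\frac18$ put $v(d)=\min\{1,\min_{[d,1/8]}\omega\}$. Extend $v$ affinely to $[\frac18,\frac12]$ so that $\int_0^{1/2}v=(\frac32)^s$. Then $v$ is nondecreasing and $v\le8$. Define $r(d)^s=\int_0^dv$ for $d\le\frac12$. Since $r^s\le v$, we have $r'=r^{1-s}v/s\ge r$. Now \eqref{DR} gives $|DR|\le Cv$ and $|(DR)^{-1}|^qJ_R\le Cr^{n-q-s}v\le Cv$.
\end{proof}

\section{A mapping with holes that equals the identity on the boundary of a cube}\label{imm}

\subsection{Construction of the immersion}
By subdividing the dyadic Whitney cubes of $\rn\setminus\Sigma$ we obtain a locally finite triangulation with
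$$
c\,\dist(\sigma,\Sigma)\le\diam\sigma\le\tfrac1{10}\dist(\sigma,\Sigma)
$$
for every $n$-simplex $\sigma$, and with finitely many simplices up to homothety. (By a homothety we mean $x\mapsto sx+b$ with $s>0$.) Let $\mS$ be the family of closed $n$-simplices contained in $\{\dist(x,\Sigma)<\frac18\}$. For $\sigma\in\mS$ let $b_\sigma$ be its barycentre and $\delta_\sigma$ its diameter. Clearly $\sum_{\sigma\in\mS}\delta_\sigma^n\le C$.

\begin{lemma}\label{j}
There is a smooth sense-preserving immersion $j$ of $\rn\setminus(\Sigma\cup\{b_\sigma:\sigma\in\mS\})$ into $\rn$ such that
\begin{enumerate}
\item[$i)$] $j=\id$ on all $n$-simplices that are not in $\mS$,
\item[$ii)$] $j(\sigma\setminus\{b_\sigma\})\subset A$ for $\sigma\in\mS$,
\item[$iii)$] up to homotheties of the domain, there are only finitely many restrictions $j|_{\sigma\setminus\{b_\sigma\}}$, $\sigma\in\mS$.
\end{enumerate}
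\end{lemma}

\begin{proof}
By induction on $k<n$ we define $j$ near the $k$-skeleton, together with a homotopy from $Dj$ to $I$ in $GL^+(n)$ modulo positive scalars. Note that such data can be transported by homotheties of the domain.

Near the closed $n$-simplices that are not in $\mS$ we take $j=\id$ and the constant homotopy. Only finitely many members of $\mS$ touch these simplices. Fix $e\in A$. Near every remaining vertex $v$ we put $j(x)=e+(x-v)/\delta_v$, where $\delta_v$ is the length of the longest edge at $v$, and we again take the constant homotopy.

Let $\sigma$ be a $k$-simplex on which $j$ is not yet defined, $1\le k<n$. The mapping $j|_{\partial\sigma}$ extends to a continuous mapping of $\sigma$ into $A$, since $A$ has the homotopy type of $S^{n-1}$ and $k-1<n-1$. The homotopy extends over $\sigma$ so that it still ends at $I$. It then starts at an extension $\Phi$ of $Dj$. Theorem \ref{hirsch} extends $j$ to a neighbourhood of $\sigma$. The homotopy extends with it, because $Dj$ is homotopic to $\Phi$ relative to a neighbourhood of $\partial\sigma$. By induction, the pairs consisting of $\sigma$ and the data near $\partial\sigma$ fall into finitely many homothety classes. We choose one extension for each class and transport it to the other members.

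Finally, let $\sigma\in\mS$. We know $j$ on a neighbourhood of $\partial\sigma$. We precompose it with a smooth embedding of $\sigma\setminus\{b_\sigma\}$ into this neighbourhood which is the identity near $\partial\sigma$. Again we make one choice for each class.
\end{proof}

\subsection{Lifting mappings close to the identity}
Fix $\rho_0>0$ so small that $b_\sigma+\rho_0\delta_\sigma\overline Q_5$ lies in the interior of $\sigma$ for every $\sigma\in\mS$. For $0<\rho\le\rho_0$ let
$$
h_\sigma(x)=b_\sigma+\rho\delta_\sigma x,\qquad
X_\rho=\{0<\dist(x,\Sigma)\le\tfrac13\}\setminus\bigcup_{\sigma\in\mS}h_\sigma(Q_{1/5}).
$$
By Lemma \ref{j} and compactness there are $c_\rho,C_\rho>0$ with the following property. For every $x\in X_\rho$ the mapping $z\mapsto j(x+\dist(x,\Sigma)z)$ is a diffeomorphism of $B(0,c_\rho)$ into a fixed compact subset of $A$, and the $C^2$ norms of this mapping and of its inverse are at most $C_\rho$.

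Hence, if $|\xi|$ is small in terms of $\rho$, the ball $B(x,c_\rho\dist(x,\Sigma))$ contains a unique point $\ell(x,\xi)$ with
$$
j(\ell(x,\xi))=j(x)+\xi .
$$
The mapping $\ell$ is smooth and $\ell(x,0)=x$. If $\varphi$ is an embedding of $A$ with $|\varphi-\id|\le\eta$, and $\eta$ is small in terms of $\rho$, we define its \emph{lift} by
$$
\varphi^j(x)=\ell\bigl(x,\varphi(j(x))-j(x)\bigr).
$$
Locally $\varphi^j=j^{-1}\circ\varphi\circ j$. By uniqueness, lifting commutes with composition and with taking inverses. The chain rule and the $C^2$ bounds give
\begin{equation}\label{lift}
\begin{aligned}
|\varphi^j(x)-x|&\le C_\rho\,\eta\dist(x,\Sigma),\\
|D\varphi^j(x)-I|&\le C_\rho\bigl(|D\varphi(j(x))-I|+\eta\bigr),
\end{aligned}
\end{equation}
and the same holds for the inverse.

The cubes $h_\sigma(Q_2)$ are the \emph{holes}. In the coordinates of a hole we write
$$
j_\sigma=j\circ h_\sigma,\qquad \ell_\sigma(x,\xi)=h_\sigma^{-1}(\ell(h_\sigma(x),\xi)),\qquad \varphi_\sigma=h_\sigma^{-1}\circ\varphi^j\circ h_\sigma .
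$$
These are defined on a neighbourhood of $\overline{A^+}$. For fixed $\rho$ there are only finitely many different $j_\sigma$, and $\ell_\sigma$ and $\varphi_\sigma$ depend on $\sigma$ only through $j_\sigma$.

\begin{prop}\label{transplant}
For every $\rho\le\rho_0$ there are $\eta_\rho>0$ and $C_\rho$ with the following property. Let $\varphi$ be an embedding of $A$ with $|\varphi-\id|\le\eta\le\eta_\rho$. Then
\begin{enumerate}
\item[$i)$] every $\varphi_\sigma$ is a $C_\rho\eta$-germ with $E(\varphi_\sigma)\le C_\rho(E(\varphi)+\eta)$;
\item[$ii)$] if $G_\sigma$ are fillings of $\varphi_\sigma$, there is an embedding $g$ of $A$ such that $g=\varphi$ where $\dist(x,\Sigma)\ge\frac14$, $g=\id$ on $\Sigma$, $g$ preserves the two sides of $\Sigma$, and
$$
E(g)\le C_\rho(E(\varphi)+\eta)+C\rho^n\sup_\sigma E(G_\sigma).
$$
\end{enumerate}
The constant $C$ does not depend on $\rho$.
\end{prop}

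\begin{proof}
Point $i)$ follows from \eqref{lift} by a change of variables on finitely many balls. The mapping $\varphi_\sigma$ is injective because the lift of $\varphi^{-1}$ is a left inverse.

For $ii)$ put $g=h_\sigma\circ G_\sigma\circ h_\sigma^{-1}$ in the holes and $g=\id$ on $\Sigma$. Put $g=\varphi^j$ on the rest of $\{\dist(x,\Sigma)\le\frac13\}$, and $g=\varphi$ where $\dist(x,\Sigma)\ge\frac14$. The last two definitions agree on their overlap by Lemma \ref{j} $i)$.

Off $\Sigma$, the mapping $g$ is a sense-preserving local homeomorphism, and $|g(x)-x|\le\frac12\dist(x,\Sigma)$. In a hole this inequality holds because $x$ and $g(x)$ lie in the same simplex. Thus $g$ is continuous and preserves $\Sigma$ and both of its sides. By Lemma \ref{deg} it is an embedding.

By \eqref{lift}, the part of $\sigma\in\mS$ outside the hole contributes at most $C_\rho\delta_\sigma^n(E(\varphi)+\eta)$ to $E(g)$. The hole contributes $\rho^n\delta_\sigma^nE(G_\sigma)$. The part of $A$ outside $\bigcup\mS$ contributes at most $C_\rho(E(\varphi)+\eta)$. We sum these and recall that $\Sigma$ is removable.
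\end{proof}

It remains to fill the holes with a bound that does not depend on $\rho$. The next two sections are devoted to the following statement.

\begin{thm}\label{filling}
In each of the settings {\rm (I)}, {\rm (II)} and {\rm (III)} there are $\eta_*>0$ and $C_*$ such that every $\eta_*$-germ $\gamma$ with $E(\gamma)\le1$ has a filling $G$ with $E(G)\le C_*$.
\end{thm}

\section{Filling a hole when $n\ne4$}\label{fill1}

\begin{proof}[Proof of Theorem \ref{filling} in the settings {\rm (II)} and {\rm (III)}]
Let $K$ be the compact set bounded by the bicollared sphere $\gamma^{-1}(\Sigma)$, and let
$$
S=\{1<\|y\|<\tfrac98\},\qquad N=K\cup\gamma^{-1}(S).
$$
By Theorems \ref{brown} and \ref{sullivan} there is a locally bi-Lipschitz homeomorphism $\Psi:\rn\setminus\{z\}\to\rn\setminus K$, with $z\in N$, that is the identity outside $N$. With $R$ as in \eqref{R} we define
$$
G=R\circ\gamma\circ\Psi\ \text{ on }Q_2\setminus\{z\},\qquad G(z)=0.
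$$
As $x\to z$, the point $\gamma(\Psi(x))$ approaches $\Sigma$. So $G$ is continuous, and it is a filling of $\gamma$.

We take $R$ from Lemma \ref{profile}, with $q=1$ in the setting (III). On $Q_2\setminus\overline N$ we have $G=R\circ\gamma$, and this part contributes at most $C$ to $E(G)$, whatever $\omega$ is.

The mapping $H=\gamma\circ\Psi$ is a homeomorphism of $N\setminus\{z\}$ onto $S$. Moreover,
\begin{align*}
\int_N|DG|^p&\le C\int_{N\setminus\{z\}}\omega(d\circ H)^p\,|DH|^p,\\
\int_{G(N)}|DG^{-1}|^q&\le C\int_S\omega(d)\,|DH^{-1}|^q,
\end{align*}
where the second line is needed only in the setting (II). Since $\Psi$ is locally bi-Lipschitz, $|DH|^p$ is integrable on $\{d\circ H>s\}$ and $|DH^{-1}|^q$ is integrable on $\{d>s\}$, for every $s>0$. We can therefore choose $\omega$ so that both right-hand sides are at most $1$.
\end{proof}

\section{Filling a hole with the help of the inverse}\label{fill2}

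In this section $n\ge2$ is arbitrary and $q=p$. We use Section \ref{imm} with $\rho=\rho_0$.

\subsection{Conjugates of translations}

\begin{lemma}\label{conj}
There is $\lambda_0>0$ with the following property. Let $0<\lambda\le\lambda_0$, let $\sigma\in\mS$, and let $\gamma$ be a germ with $E(\gamma)\le K$. Then the mappings $\gamma\circ\ell_\sigma(\cdot,\tau)\circ\gamma^{-1}$, $\tau\in B(0,\lambda)$, have fillings $G_\tau$, continuous in $\tau$, with $\Ex E(G_\tau)\le C(K,\lambda)$.
\end{lemma}

\begin{proof}
{\bf Step 1. Switching off the translation.}
Let $Z=\{x\in A^+:\|\gamma(x)\|\le1\}$. We shall choose a function $\theta:A^+\to[0,1]$ whose Lipschitz constant depends only on $n$, whose zero set is $Z$, and which equals $1$ outside $Q_{3/2}$. Put
$$
\alpha_\tau(x)=\ell_\sigma(x,\theta(x)\tau).
$$
Since $\ell_\sigma$ is smooth and $\ell_\sigma(x,0)=x$, the Lipschitz constant of $\alpha_\tau-\id$ is at most $C|\tau|$. For small $\lambda_0$ the mapping $\alpha_\tau$ is therefore $2$-bi-Lipschitz. It fixes every point of $Z$. If $z=\alpha_\tau(x)$, then
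\begin{equation}\label{move}
|z-x|\le C|\tau|\theta(x)\quad\text{and hence}\quad\tfrac12\theta(x)\le\theta(z)\le2\theta(x).
\end{equation}
If moreover $x\notin Z$, then
$$
\tau=\frac{j_\sigma(z)-j_\sigma(x)}{\theta(x)} .
$$
For fixed $x$ this expresses $\tau$ as a $C/\theta(x)$-Lipschitz function of $z$. For fixed $z$ it expresses $\tau$ as a $C/\theta(z)$-Lipschitz function of $x$, by \eqref{move}. It follows that
\begin{equation}\label{density}
\text{the distributions of $\alpha_\tau(x)$ and $\alpha_\tau^{-1}(x)$ have density at most }C(\lambda)\theta(x)^{-n}
\end{equation}
whenever $1<\|\gamma(x)\|<3$.

Let $W_\tau=\gamma\circ\alpha_\tau\circ\gamma^{-1}$. This embedding is the identity on $\Sigma$ and on its inner side, so it preserves the outer side. With $R$ as in \eqref{R} we define
$$
G_\tau=R\circ W_\tau\circ R^{-1}\ \text{ on }Q_2\setminus\{0\},\qquad G_\tau(0)=0 .
$$
This is a filling of $\gamma\circ\ell_\sigma(\cdot,\tau)\circ\gamma^{-1}$, and $G_\tau^{-1}=R\circ W_\tau^{-1}\circ R^{-1}$.

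Let $U=\{1<\|y\|<3\}$. Suppose that $\theta$ and $R$ satisfy
\begin{equation}\label{goal}
\bigl|DR(W_\tau^{\pm1}(y))\bigr|^p\,|DR(y)^{-1}|^p\,J_R(y)\le C(K)\,\theta(\gamma^{-1}(y))^n
\end{equation}
for all $\tau$ and a.e.\ $y\in U$. In the first factor we read $|DR|$ as the local Lipschitz constant. Put $w=(\theta\circ\gamma^{-1})^n$. A change of variables, Lemma \ref{comp} and \eqref{density} then give
$$
\Ex\int|DG_\tau^{\pm1}|^p\le C(K)\,\Ex\int_Uw\,|DW_\tau^{\pm1}|^p\le C(K,\lambda)\int_{A^+}|D\gamma|^p\int_U|D\gamma^{-1}|^p .
$$
This proves the lemma, since the origin is removable. It remains to achieve \eqref{goal}.

\medskip
\noindent{\bf Step 2. The case $p<n$.}
Let $\theta(x)=\min\{1,4\dist(x,Z)\}$. Then $\theta(\gamma^{-1}(y))\ge\frac14$ for $d(y)\ge\frac18$. We take $R$ from Lemma \ref{profile} with $q=p$ and
$$
\omega(d)=\min\{\theta(\gamma^{-1}(y))^n:\|y\|=1+d\}.
$$
This gives \eqref{goal}.

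\medskip
\noindent{\bf Step 3. The case $p\ge n$.}
Let $L(d)=d^{-2n}$. Put $\theta_0=0$ on $Z$ and
$$
\theta_0(x)=\exp\Bigl(-\tfrac12L\bigl(\min\{d(\gamma(x)),\tfrac14\}\bigr)\Bigr)\qquad\text{for }x\notin Z.
$$
The maximum of $\theta_0$ is $\mu=\exp(-\frac12L(\frac14))$. The function
$$
\theta(x)=\mu^{-1}\inf_{z\in A^+}\bigl(\theta_0(z)+|x-z|\bigr)
$$
has the properties required in Step 1, and $\theta\le\theta_0/\mu$.

Let $y\in U$ and write $x=\gamma^{-1}(y)$, $d=d(y)$, $L=L(d)$. Suppose that $d\le d_0$, where $d_0=d_0(K)$ is small. If $|z-x|\le\theta_0(x)=e^{-L/2}$, then \eqref{mod} gives $|\gamma(z)-y|\le C(K)L^{-1/n}=C(K)d^2$. Hence
\begin{equation}\label{L}
|L(d(\gamma(z)))-L|\le C(K)\,d\,L\le\tfrac13L .
\end{equation}
Only such points $z$ matter in the infimum that defines $\theta(x)$, and so
\begin{equation}\label{theta}
\theta(x)\ge e^{-2L/3}.
\end{equation}
By \eqref{move}, the points $z=\alpha_\tau^{\pm1}(x)$ are also of this kind, provided that $\lambda_0$ is small compared with $\mu$. Thus \eqref{L} holds with $\gamma(z)=W_\tau^{\pm1}(y)$.

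Let $r(d)=e^{-L(d)}$ for $d\le\frac14$, and let $r$ be affine on $[\frac14,\frac12]$. For $d\le d_0$ we get from \eqref{DR} and \eqref{L} that the left-hand side of \eqref{goal} is at most
$$
C\,d^{-(2n+1)(p+1)}\exp\bigl(pC(K)\,d\,L-nL\bigr)\le Ce^{-2nL/3},
$$
after decreasing $d_0$ if necessary. Together with \eqref{theta} this gives \eqref{goal} for $d\le d_0$.

For $d\ge d_0$ the value $\theta(x)$ is bounded below in terms of $K$, by \eqref{mod}. The left-hand side of \eqref{goal} is bounded there, because $R$ is Lipschitz. So \eqref{goal} holds on all of $U$.
\end{proof}

We can now switch off a conjugated translation across $\Sigma$ at finite cost.

\begin{lemma}\label{switch}
There are $\eta_1,\lambda_1>0$ with the following property. Let $0<\lambda\le\lambda_1$ and let $\varphi$ be an $\eta_1$-germ with $E(\varphi)\le K$. Then there are embeddings $\Lambda_\tau$ of $A$, continuous in $\tau\in B(0,\lambda)$, such that
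\begin{enumerate}
\item[$i)$] $\Lambda_\tau=\varphi\circ T_\tau\circ\varphi^{-1}$ where $\dist(x,\Sigma)\ge\frac14$,
\item[$ii)$] $\Lambda_\tau=\id$ on $\Sigma$, and $\Lambda_\tau$ preserves the two sides of $\Sigma$,
\item[$iii)$] $\Ex E(\Lambda_\tau)\le C(K,\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The embedding $\psi=\varphi\circ T_\tau\circ\varphi^{-1}$ of $A$ satisfies $|\psi-\id|\le2\eta_1+\lambda_1$. By Lemma \ref{comp}, applied to $\psi$ and to $\psi^{-1}$, we have $\Ex E(\psi)\le C(K,\lambda)$. Lifting commutes with composition, so
$$
\psi_\sigma=\varphi_\sigma\circ\ell_\sigma(\cdot,\tau)\circ\varphi_\sigma^{-1}\qquad\text{on }A.
$$
By Proposition \ref{transplant} $i)$, each $\varphi_\sigma$ is a germ with $E(\varphi_\sigma)\le C(K)$. Lemma \ref{conj} provides fillings of $\psi_\sigma$, one family for each of the finitely many $j_\sigma$. We apply Proposition \ref{transplant} $ii)$ to $\psi$ and average over $\tau$.
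\end{proof}

By $ii)$, we may replace $\Lambda_\tau$ by the identity on either side of $\Sigma$ and still have an embedding.

\subsection{Making a germ periodic}

\begin{proof}[Proof of Theorem \ref{filling} in the setting {\rm (I)}]
{\bf Step 1. Three radial copies of $\gamma$.}
Let $t=t(x)=\log_2\|x\|$. For an increasing piecewise affine function $a$ put $\hat a(x)=2^{a(t(x))}x/\|x\|$ and $\gamma_a=\hat a^{-1}\circ\gamma\circ\hat a$. On $[-210,-90]$ let
$$
a(t)=\frac{t+200}{1000},\qquad c(t)=\frac{t+100}{1000}.
$$
Let $b=c$ for $t\le-180$, let $b=a$ for $t\ge-120$, and let $b$ be affine in between. It is increasing because $a>c$. Extend $c$ to an increasing piecewise affine function with $c(t)=t$ for $t\ge\frac12$.

These are fixed functions. If $\eta_*$ is small, then $\gamma_a$ and $\gamma_b$ are defined for $-205<t<-95$, and $\gamma_c$ is defined for $-205<t<1$. All three have energy at most $C$ and are as close to the identity as we wish. Furthermore $\gamma_c=\gamma$ on $Q_2\setminus Q_{7/4}$. Since $a(t)=c(t+100)$ for $t$ near $-200$, we have
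\begin{equation}\label{period}
\gamma_a(x)=2^{-100}\gamma_c(2^{100}x)\qquad\text{for $t(x)$ near $-200$}.
\end{equation}

\medskip
\noindent{\bf Step 2. Two cancellations.}
Let $\tau$ and $\tau'$ be independent and uniformly distributed in $B(0,\lambda)$, where $\lambda$ is a fixed number much smaller than $2^{-210}\lambda_1$. We work on the shell $-202<t<-98$.

Near $t=-190$ we have $\gamma_b=\gamma_c$. We apply Lemma \ref{switch} there, after a dilation, with $\varphi=\gamma_c^{-1}$, and we use Lemma \ref{comp} on the rest of the shell. This gives mappings $P_\tau$ with $\Ex E(P_\tau)\le C$ and
$$
P_\tau=\id\ \text{ for }t\le-190,\qquad P_\tau=\gamma_b^{-1}\circ T_\tau\circ\gamma_c\ \text{ for }t\ge-189 .
$$
They are embeddings, since $\Lambda_\tau$ has the same image as the mapping it replaces. Near $t=-110$ we have $\gamma_b=\gamma_a$. In the same way we get embeddings $S_{\tau'}$ with $\Ex E(S_{\tau'})\le C$ and
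$$
S_{\tau'}=\gamma_a\circ T_{\tau'}\circ\gamma_b^{-1}\ \text{ for }t\le-111,\qquad S_{\tau'}=\id\ \text{ for }t\ge-110 .
$$

\medskip
\noindent{\bf Step 3. One period.}
Fix a smooth function $\chi$ with $\chi=1$ for $-195\le t\le-105$ and $\chi=0$ for $t\notin(-197,-103)$. The mapping $\tilde T_\tau(x)=x+\chi(x)\tau$ is $2$-bi-Lipschitz. Define
$$
G=\begin{cases}
\gamma_a\circ\tilde T_{\tau'}\circ P_\tau&\text{for }-200\le t\le-149,\\
S_{\tau'}\circ\tilde T_\tau\circ\gamma_c&\text{for }-151\le t\le-100.
\end{cases}
$$
On the overlap both expressions equal $\gamma_a\circ T_{\tau'}\circ\gamma_b^{-1}\circ T_\tau\circ\gamma_c$. Moreover, $G=\gamma_a$ near $t=-200$ and $G=\gamma_c$ near $t=-100$.

We estimate the first expression. For $t<-191$ it is $\gamma_a\circ\tilde T_{\tau'}$, which has energy at most $C$. For $t>-192$ it is $\gamma_a\circ T_{\tau'}\circ P_\tau$, with inverse $P_\tau^{-1}\circ T_{-\tau'}\circ\gamma_a^{-1}$. Fix $\tau$ and apply Lemma \ref{comp} in the variable $\tau'$, to the mapping and, on a slightly larger shell, to its inverse. The average energy is at most $C(1+E(P_\tau))$. Averaging over $\tau$ gives the bound $C$.

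The second expression is estimated in the same way, with the roles of $\tau$ and $\tau'$ exchanged. We fix a pair $(\tau,\tau')$ for which the sum of the two energies is at most $C$.

\medskip
\noindent{\bf Step 4. The filling.}
Put $G=\gamma_c$ for $-100\le t<1$. Extend $G$ inwards by
$$
G(x)=2^{-100}G(2^{100}x)\quad\text{for }t(x)\le-200,\qquad G(0)=0 .
$$
By \eqref{period}, $G$ is continuous on $Q_2$ and is a sense-preserving local homeomorphism off the origin. Only the origin is mapped to the origin. By Lemma \ref{deg}, $G$ is an embedding, and hence a filling of $\gamma$. Each period has $2^{-100n}$ times the energy of the preceding one, so $E(G)\le C_*$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main2}}

\subsection{Making the mapping affine on one cube}

\begin{prop}\label{cutoff}
In each of the three settings, and for every $\eps>0$, there is $\eta>0$ with the following property. Let $\varphi$ be an embedding of $Q_4$ with $|\varphi-\id|\le\eta$ and $E(\varphi)\le\eta$. Then there is an embedding $g$ of $Q_2$ such that
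\begin{enumerate}
\item[$i)$] $g=\varphi$ outside $Q_{3/2}$ and $g(Q_2)=\varphi(Q_2)$,
\item[$ii)$] $g=\id$ on $\overline Q_1$,
\item[$iii)$] $E(g)\le\eps$.
\end{enumerate}
In the setting {\rm (I)}, if $\varphi$ satisfies both $(N)$ and $(N^{-1})$, then so does $g$. In the other two settings, if $\varphi$ satisfies $(N^{-1})$, then so does $g$.
\end{prop}

\begin{proof}
Choose $\rho\le\rho_0$ with $C\rho^nC_*\le\frac\eps2$, where $C$ is the constant in Proposition \ref{transplant} $ii)$. Then choose $\eta\le\eta_\rho$ with $2C_\rho\eta\le\min\{\eta_*,1,\frac\eps2\}$. By Proposition \ref{transplant} $i)$ and Theorem \ref{filling}, every $\varphi_\sigma$ has a filling of energy at most $C_*$. We take the embedding from Proposition \ref{transplant} $ii)$ and redefine it as the identity on $Q_1$. Two embeddings of $Q_2$ that agree near the boundary have the same image. This proves $i)$--$iii)$.

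Outside a countable union of points and boundaries of cubes, whose image is a null set, $g$ is locally a finite composition of locally bi-Lipschitz homeomorphisms, $\varphi$ and $\varphi^{-1}$. The factor $\varphi^{-1}$ occurs only in the setting (I). This gives the last claim.
\end{proof}

\subsection{The exhaustion}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
We use the setting (I) for Theorem \ref{main}. For Theorem \ref{main2} we use (II) or (III), and in (III) the estimates for the derivative of the inverse are to be ignored.

Fix $0<\eps<\frac14$ and let $\eps_k=2^{-k}\eps$. We construct homeomorphisms $g_k:\Omega\to\Omega'$ that satisfy the assumptions made on $f$. We also construct open sets $\Omega_k$ such that $\Omega\setminus\Omega_k$ is a finite union of disjoint closed cubes, on each of which $g_k$ is affine. We start with $g_1=f$ and $\Omega_1=\Omega$.

Let $g_k$ be given. At a.e.\ $x\in\Omega_k$ it is differentiable, the matrix $M=Dg_k(x)$ is invertible, and $x$ is an $L^p$-Lebesgue point of $Dg_k$. By $(N^{-1})$ we may also assume that $g_k(x)$ is an $L^q$-Lebesgue point of $Dg_k^{-1}$, with the value $M^{-1}$. The embeddings
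$$
\varphi_r(z)=\frac1rM^{-1}\bigl(g_k(x+rz)-g_k(x)\bigr),\qquad z\in Q_4,
$$
then satisfy $\varphi_r\to\id$ uniformly and $E(\varphi_r)\to0$ as $r\to0$.

We apply Proposition \ref{cutoff}, with an error that is small in terms of $M$ and $\eps_k$, and undo the normalization. For all small $r$ we obtain an embedding $\tilde g$ of the cube $Q=x+rQ_2$. It agrees with $g_k$ near $\partial Q$, has the image $g_k(Q)$, is affine on $x+r\overline Q_1$, and satisfies
\begin{equation}\label{step}
\int_Q|D\tilde g-Dg_k|^p+\int_{g_k(Q)}|D\tilde g^{-1}-Dg_k^{-1}|^q\le\eps_k\mathcal L^n(Q).
\end{equation}
For small $r$ we also have $\overline Q\subset\Omega_k$ and
\begin{equation}\label{small}
\diam Q\le\eps_k\dist(Q,\partial\Omega),\qquad \diam g_k(Q)\le\eps_k\dist(g_k(Q),\partial\Omega').
\end{equation}

By the Vitali covering theorem, finitely many such cubes with disjoint closures cover at least half of the measure of $\Omega_k$. We define $g_{k+1}$ by making the replacement on each of them. We obtain $\Omega_{k+1}$ by removing the closed inner cubes $x+r\overline Q_1$ from $\Omega_k$. Then
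$$
\mathcal L^n(\Omega_{k+1})\le(1-2^{-n-1})\mathcal L^n(\Omega_k),
$$
and $g_{k+1}$ has the required Lusin properties by Proposition \ref{cutoff}.

By \eqref{small}, the sequences $g_k$ and $g_k^{-1}$ converge uniformly to mappings $g$ and $h$. Their distances from $f$ and $f^{-1}$ are at most $C\eps$. Again by \eqref{small},
$$
\dist(g(x),\partial\Omega')\ge\dist(f(x),\partial\Omega')\prod_k(1-\eps_k)>0,
$$
so $g$ maps $\Omega$ into $\Omega'$. Similarly $h$ maps $\Omega'$ into $\Omega$. Passing to the limit in $g_k\circ g_k^{-1}=\id$ and $g_k^{-1}\circ g_k=\id$, we see that $g$ is a homeomorphism of $\Omega$ onto $\Omega'$ with inverse $h$.

We have $g=g_k$ outside $\Omega_k$, and $\mathcal L^n(\Omega_k)\to0$. Thus $g$ is countably piecewise affine. Summing \eqref{step} gives
$$
\|Dg-Df\|_{L^p}\le C\eps^{1/p},\qquad \|Dg^{-1}-Df^{-1}\|_{L^q}\le C\eps^{1/q},
$$
with $C$ independent of $\eps$. Each $g_{k+1}-g_k$ has compact support, so $g-f\in W^{1,p}_0$. Letting $\eps\to0$ gives the required sequence.
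\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $V(M)=1+|M|^p+|M^{-1}|^p\det M$. Since $p\ge n$, the mappings $f$ and $f_k$ satisfy both Lusin conditions. They are sense-preserving and differentiable a.e., so their Jacobians are positive a.e. By a change of variables,
$$
\int_\Omega V(Df_k)=\mathcal L^n(\Omega)+\int_\Omega|Df_k|^p+\int_{\Omega'}|Df_k^{-1}|^p\ \longrightarrow\ \int_\Omega V(Df).
$$
Every subsequence has a further subsequence along which $Df_k\to Df$ a.e. Since $|W|\le CV$, the claim follows from the generalized dominated convergence theorem.
\end{proof}

\begin{remark}
The construction acts only near points where the mapping is close to an invertible affine one. This is why the assumption $J_f\neq0$ appears and why a closed null set is left untreated. We do not know whether the first conclusion of Theorem \ref{main2} holds for $n=4$, or for $n\ge5$ without the assumption on the Jacobian.
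\end{remark}

\end{document}
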